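\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbb X}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Uc}{\mathcal U}
\newcommand{\res}{\operatorname{res}}
\newcommand{\eps}{\varepsilon}

\title{Convex selections in Zygmund spaces\\
and Lipschitz selections on trees of cubes}
\author{Claude}
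\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Shvartsman reformulated the problem of finding a function in
$C^k\Lambda^m_\omega(\R^n)$ subject to convex constraints as a Lipschitz
selection problem in a hyperbolic jet-space. We prove a finiteness principle
for such constraints. A family of closed convex sets $\Kc(x)\subset\R^D$ has a
selection of class $C^k\Lambda^m_\omega$ provided all its $N$-point subfamilies
have selections of norm at most one. This holds for all $k,m,n,D$ and every
majorant $\omega$, with constants independent of $\omega$, and also for a class
of convex constraints on jets. We show that the optimal $N$ for convex sets is
the same as for hyperplanes. In particular, it equals $3\cdot2^{n-1}$ for
obstacle problems in the classical Zygmund space.
\end{abstract}

\section{Introduction}

Let $k\ge0$ and $m,n,D\ge1$ be integers. We write $\omega\in\Omega_m$ if
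$\omega$ is a continuous non-decreasing function on $[0,\infty)$,
$\omega(0)=0$, and $\omega(t)/t^m$ does not increase. We normalize by
$\omega(1)=1$. The space $\X=C^k\Lambda^m_\omega(\R^n;\R^D)$ consists of the
$C^k$ mappings $F:\R^n\to\R^D$ for which
\[
\|F\|_\X:=\sum_{|\alpha|\le k}\sup_x|\partial^\alpha F(x)|
+\sum_{|\alpha|=k}\sup_{x,\,h\ne0}
\frac{|\Delta^m_h\partial^\alpha F(x)|}{\omega(\|h\|)}<\infty .
\]
Here $\Delta^m_h$ is the $m$-th difference with step $h$. The case $m=1$ gives
$C^{k,\omega}$. The case $k=0$, $\omega(t)=t^{m-1}$, $m\ge2$, gives the Zygmund
space $\mathbf Z_m$.

Let $\Pc_k$ be the space of $\R^D$-valued polynomials of degree at most $k$,
and let $T^k_xF\in\Pc_k$ be the Taylor polynomial of $F$ at $x$. Our subject is
the following question, posed for $D=1$ by Shvartsman
\cite[Problem 5.2]{Sh2}.

\begin{problem}\label{prob}
Let $S\subset\R^n$ and let $G(x)\subset\Pc_k$, $x\in S$, be closed convex sets.
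When is there an $F\in\X$ with $T^k_xF\in G(x)$ for all $x\in S$?
\end{problem}

We call such an $F$ a \emph{selection} of $G$ on $S$. An integer $N$ is a
\emph{finiteness number} for a class of constraints $G$ if the existence of
selections of norm at most $1$ on all subsets of at most $N$ points implies the
existence of a selection on $S$, with norm bounded independently of $S$ and $G$.

Whitney's extension problem \cite{W} is the case $D=1$,
$G(x)=\{P:P(x)=f(x)\}$. For it, Shvartsman \cite{Sh1} obtained the finiteness
number $3\cdot2^{n-1}$ in $\Lambda^2_\omega=C^0\Lambda^2_\omega$, and this
number is sharp for $\mathbf Z_2$. On the line, results of Jonsson, Shevchuk
and Galan give the number $k+m+1$; see \cite{She} and \cite[\S1]{Sh2}. Brudnyi
and Shvartsman \cite{BS} treated prescribed $k$-jets for $m=2$, and Fefferman
\cite{F1,F2} proved finiteness for $m=1$ and all $k,n$.

For general convex constraints on the values of $F$, finiteness was proved by
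Fefferman, Israel and Luli \cite{FIL} in $C^{k,1}$. Jiang, Luli and O'Neill
\cite{JLO} lowered the number to $2^{\dim\Pc_k}$; see \cite{JLO2} for related
results involving $C^{k,\omega}$. Fefferman and Shvartsman \cite{FS} settled
the case of Lipschitz mappings on metric spaces. These selection theorems all
concern $m=1$.

For arbitrary $m$, the main results of \cite{Sh2} identify $\X$ with a space of
Lipschitz mappings from the hyperbolic space of cubes into a jet-space,
provided $\omega$ is quasipower, i.e.,
$\int_0^t\omega(s)\,ds/s\le C_\omega\omega(t)$. This turns
Problem~\ref{prob} into a Lipschitz selection problem \cite[Theorem 5.3]{Sh2},
which is left open there. We give a finiteness criterion for it, for every $m$
and without the quasipower assumption.

\section{Selections in Zygmund spaces and finiteness numbers}

\begin{definition}
A closed convex set $G\subset\Pc_k$ is \emph{stable at $x$} if
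$P+T^k_x(\varphi(P'-P''))\in G$ whenever $P,P',P''\in G$ and $\varphi$ is a
scalar polynomial with $\varphi(x)=0$.
\end{definition}

For $k=0$ every closed convex set is stable. For any $k$, the set
$\{P:P(x)\in\Kc\}$ is stable if $\Kc\subset\R^D$ is closed and convex, and so
is every coset of a submodule of the module of $k$-jets at $x$. If $G$ is
stable at $x$ and smooth functions $\theta_i\ge0$ sum to $1$ near $x$, then
\begin{equation}\label{stable}
T^k_xF_i\in G\ \text{ for all }i\quad\Longrightarrow\quad
T^k_x\Big(\sum\theta_iF_i\Big)\in G ,
\end{equation}
because $\sum\theta_iF_i=\sum\theta_i(x)F_i+\sum(\theta_i-\theta_i(x))(F_i-F_1)$.

\begin{theorem}\label{main}
There are constants $N$ and $\gamma$, depending only on $k,m,n,D$, with the
following property. Let $\omega\in\Omega_m$, let $S\subset\R^n$ be arbitrary,
and let $G(x)$ be stable at $x$ for each $x\in S$. If $G$ has a selection of
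norm at most $1$ on every subset of $S$ with at most $N$ points, then $G$ has a
selection on $S$ of norm at most $\gamma$.
\end{theorem}

Thus for $k=0$, and in particular for all the spaces $\mathbf Z_m$, finiteness
holds in Problem~\ref{prob} with no restriction on $G$. For $k\ge1$ some
restriction is needed.

\begin{example}
Let $S$ be the unit circle in $\R^2$, $D=1$, and
$G(x)=\{P:\nabla P(x)=(-x_2,x_1)\}$. Integration around $S$ shows that there is
no selection. However, any $N$ points miss an open arc of length $2\pi/N$, so a
smoothly cut off branch of the polar angle is a selection on them, with norm
bounded in terms of $N,k,m$.
\end{example}

Our second theorem says that convex constraints on values need no more points
than linear ones.

\begin{theorem}\label{number}
Fix $k,m,n,D,\omega$ and consider constraints $F(x)\in\Kc(x)$. The least
finiteness number for closed convex sets $\Kc(x)\subset\R^D$ equals the least
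finiteness number for affine hyperplanes. For $D=1$ it is therefore the least
finiteness number in Whitney's problem for $\X$.
\end{theorem}

Together with the results quoted in Section 1, this yields the following.

\begin{corollary}
Let $D=1$ and let $g_\pm:\R^n\to[-\infty,\infty]$ be arbitrary. The problem of
finding $F\in\X$ with $g_-\le F\le g_+$ has a finiteness number. One can take
$k+m+1$ if $n=1$, and $3\cdot2^{n-1}$ if $\X=\Lambda^2_\omega(\R^n)$. The
latter number is sharp for $\mathbf Z_2$.
\end{corollary}

This includes extension by non-negative functions: take $g_\pm=f$ on the domain
of $f$, and $g_-=0$, $g_+=\infty$ elsewhere. We do not determine the common
value in Theorem~\ref{number} for general parameters. The number $N$ produced
by our proof is very large.

In Section 3 we replace the hyperbolic space of cubes by trees whose nodes are
chains of cubes, and we recover $F$ by averaging over the chains. This is in
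the spirit of the averaging over dyadic grids of Garnett and Jones \cite{GJ}.
Section 4 contains the main step, a selection theorem on trees. Its use of
nested convex sets and of an induction over sets of multi-indices follows
\cite{F1,FIL,FS}. The additional difficulty is that a direction in which the
constraints leave room at one scale may leave none at a smaller scale, and that
this happens at different rates in different degrees. Section 5 proves
Theorems~\ref{main} and~\ref{number}. There the shape field theorem of
\cite{FIL,JLO} is used to pass from a node to its children.

\section{The space $C^k\Lambda^m_\omega$ and trees of cubes}

All coordinate spaces carry the maximum norm, and $Q(x,r)$ is the closed cube
with centre $x$ and radius $r$. We put
\[
L:=k+m-1,\qquad d:=\dim\Pc_L .
\]
Constants $C$, and those implicit in $\approx$, depend only on $k,m,n,D$. The
same is true of a number $\eta\in(0,1/4]$, which will be supplied by
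Theorem~\ref{tree}.

In this section $S$ is finite, and its points are more than $4r_*$ apart. We
use a sequence of scales of Oskolkov type; compare \cite{BK}. Put $r_0=1$ and
let $r_{i+1}$ be the largest $r>0$ with
\begin{equation}\label{scales}
\omega(r)\le\eta^m\omega(r_i),\qquad \omega(r)/r^m\ge2\omega(r_i)/r_i^m .
\end{equation}
If there is no such $r$, then $\omega(r)/r^m<2\omega(r_i)/r_i^m$ for all $r$,
and we take any $r_{i+1}\le r_*$ satisfying the first inequality. We stop at
the first $I\ge1$ with $r_I\le r_*$. The first inequality implies
$r_{i+1}\le\eta r_i$ for $i<I$. Put $r_{I+1}:=r_I$ and
\[
w_i:=r_i^k\omega(r_i),\qquad
b_{i,j}:=\max\{w_ir_i^{-j},\,w_{i+1}r_{i+1}^{-j}\}.
\]
For $i<I$ let $q_i=k$ if the first inequality in \eqref{scales} is an equality
at $r_{i+1}$, and let $q_i=L+1$ otherwise. In both cases
$w_ir_i^{-q_i}\approx w_{i+1}r_{i+1}^{-q_i}$, so
\begin{equation}\label{b1}
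b_{i,j}\approx w_ir_i^{-j}\quad(j\le q_i),\qquad
b_{i,j}\approx w_{i+1}r_{i+1}^{-j}\quad(j\ge q_i).
\end{equation}
Summing geometric series, we also get
\begin{equation}\label{b2}
\sum_{a=i}^I\omega(r_a)\le2\omega(r_i),\qquad
\sum_{a<i}b_{a,L+1}\le Cw_ir_i^{-L-1}.
\end{equation}

An \emph{$i$-block of size $M$} is a $C^{L+1}$ mapping $u:\R^n\to\R^D$ with
$|\nabla^ju|\le Mb_{i,j}$ for $j\le L+1$. Since $b_{i,j-1}\le r_ib_{i,j}$,
multiplication by a function $\theta$ with $|\nabla^j\theta|\le Cr_i^{-j}$
increases the size by at most a constant factor.

\begin{lemma}\label{blocks}
(a) If $u_i$ is an $i$-block of size $M$ for $0\le i\le I$, then
$\|\sum u_i\|_\X\le CM$.

(b) If $\|F\|_\X\le1$, there are $i$-blocks $u_i$ of size $C$ such that
$T^k_xF=T^k_x\sum u_i$ for all $x\in S$.
\end{lemma}

\begin{proof}
(a) For $j\le k$ we have $b_{i,j}\le C\omega(r_i)$, which controls the first
sum in the norm. For $|\alpha|=k$ and $t=\|h\|$,
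\[
|\Delta^m_h\partial^\alpha u_i|\le CM\min\{\omega(r_i),\,t^mb_{i,L+1}\}.
\]
Let $r_{a+1}<t\le r_a$. By \eqref{b2}, the terms with $i>a$ contribute at most
$CM\omega(r_{a+1})$, and those with $i<a$ at most $CMt^m\omega(r_a)/r_a^m$. By
\eqref{b1}, the term $i=a$ obeys one of these two bounds. Both are at most
$CM\omega(t)$. If $t>1$ use the first entry of the minimum for all $i$, and if
$t\le r_I$ use the second.

(b) Take a smooth $\phi$ supported in $Q(0,1)$ with integral $1$, and put
\[
F_t:=F-(-1)^{L+1}\int\Delta^{L+1}_{th}F\;\phi(h)\,dh .
\]
Then
\begin{equation}\label{approx}
|\nabla^j(F-F_t)|\le Ct^{k-j}\omega(t)\quad(j\le k),\qquad
|\nabla^{L+1}F_t|\le C\omega(t)/t^m .
\end{equation}
For the first estimate, write $k-j$ of the differences as integrals of
derivatives. For the second, note that $F_t$ is a linear combination of
mollifications of $F$ at scales comparable to $t$. By the Whitney--Brudnyi
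inequality \cite{Br}, on each cube of radius $(L+1)t$ every $k$-th derivative
of $F$ is within $C\omega(t)$ of a polynomial of degree less than $m$. Now put
$m$ derivatives on the mollifier.

Let $u_0=F_{r_1}$ and $u_i=F_{r_{i+1}}-F_{r_i}$ for $0<i<I$. The block bounds
for $j\le k$ and $j=L+1$ follow from \eqref{approx}. The others follow from
\eqref{b1} and the Landau--Kolmogorov inequality between the orders $k$ and
$L+1$. Finally, let $u_I$ be the sum over $x\in S$ of the polynomials
$T^k_x(F-F_{r_I})$, each smoothly cut off to $Q(x,r_I)$.
\end{proof}

For each $i\le I$ take a smooth non-negative partition of unity
$\{\psi_{i,z}\}$ indexed by the grid $\frac14\eta r_i\mathbb Z^n$, with
$\psi_{i,z}$ supported in $Q(z,\eta r_i/4)$ and
$|\nabla^j\psi_{i,z}|\le Cr_i^{-j}$ for $j\le L+1$. A \emph{node of generation
$i$} is a chain $\nu=(z_0,\dots,z_i)$ of points of the successive grids with
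$\|z_{a+1}-z_a\|\le\eta r_a/2$. We write $\nu\prec\mu$ if $\mu$ properly
extends $\nu$. Each node of generation $0$ is the root of a finite tree. Put
\[
x_\nu=z_i,\quad r_\nu=r_i,\quad w_\nu=w_i,\quad
\psi_\nu=\psi_{i,z_i},\quad Q_\nu=Q(x_\nu,r_\nu).
\]
Then
\begin{equation}\label{eta}
r_\mu\le\eta r_\nu\quad\text{and}\quad\|x_\mu-x_\nu\|\le\eta r_\nu
\qquad\text{whenever }\nu\prec\mu ,
\end{equation}
and hence $Q_\mu\subset Q_\nu$.

Let $\Mc$ be the set of the $d$ pairs formed by a multi-index of order at most
$L$ and a component of $\R^D$. For $\alpha\in\Mc$, the \emph{degree} $|\alpha|$
is the order of the multi-index, and $\partial^\alpha v$ is the corresponding
derivative of that component of $v$. The \emph{coordinates} and the norm of
$v\in\Pc_L$ at $\nu$ are
\[
v_{\nu,\alpha}:=r_\nu^{|\alpha|}\partial^\alpha v(x_\nu),\qquad
|v|_\nu:=\max_{\alpha\in\Mc}|v_{\nu,\alpha}| .
\]
Let $B_\nu=\{v:|v|_\nu\le w_\nu\}$. Let $\Uc_\nu$ be the set of families
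$(\delta_\mu)$ in $B_\nu$, indexed by the children of $\nu$, such that
$\delta_\mu-\delta_{\mu'}\in B_\mu$ whenever $\|x_\mu-x_{\mu'}\|\le r_\mu$.

\begin{lemma}\label{glue}
Let the sets $G(x)$ be stable. Let $P_\nu\in\Pc_L$ be given for all nodes, with
$P_\nu=0$ in generation $0$ and $(P_\mu-P_\nu)_\mu\in M\Uc_\nu$ in generations
less than $I$. Suppose that each $\nu$ of generation $I$ has an $I$-block
$u_\nu$ of size $M$ with $T^k_x(P_\nu+u_\nu)\in G(x)$ for $x\in S\cap Q_\nu$.
Then $G$ has a selection on $S$ of norm at most $CM$.
\end{lemma}

\begin{proof}
Put $\Psi_\nu=\prod_{\xi\preceq\nu}\psi_\xi$, and let $\sum^{(i)}$ denote
summation over generation $i$. The functions $\psi_\mu$ of the children of
$\nu$ sum to $1$ near the support of $\psi_\nu$. Hence $\sum^{(i)}\Psi_\nu=1$,
and by \eqref{stable} the mapping $F=\sum^{(I)}\Psi_\nu(P_\nu+u_\nu)$ satisfies
the constraints.

Expand $\nabla^j\Psi_\nu$ by Leibniz's rule and sum the absolute values over
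all $z_0,\dots,z_i$. The factors that are not differentiated sum to $1$, and at
most $j$ factors are differentiated. Therefore
\begin{equation}\label{psi}
\sum\nolimits^{(i)}|\nabla^j\Psi_\nu|
\le C\Big(\sum_{a\le i}r_a^{-1}\Big)^j\le Cr_i^{-j},\qquad j\le L+1 .
\end{equation}
For $\nu$ of generation $i<I$ put $u_\nu=\sum_\mu\psi_\mu\delta_\mu$, where
$\mu$ runs over its children and $\delta_\mu=P_\mu-P_\nu$. Near a point lying
in the supports of $\psi_\nu$ and $\psi_\mu$ we have
$u_\nu=\delta_\mu+\sum_{\mu'}\psi_{\mu'}(\delta_{\mu'}-\delta_\mu)$. So
$|\nabla^ju_\nu|\le CMb_{i,j}$ on the support of $\psi_\nu$. Telescoping gives
$F=\sum_{i=0}^I\sum^{(i)}\Psi_\nu u_\nu$. By \eqref{psi} the inner sum is an
$i$-block of size $CM$, and Lemma~\ref{blocks}(a) applies.
\end{proof}

\section{Lipschitz selections on trees}

An \emph{$\eta$-tree} is a finite rooted tree $\Tc$ whose nodes carry points
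$x_\nu$ and positive numbers $r_\nu,w_\nu$ satisfying \eqref{eta}. The weights
$w_\nu$ are arbitrary. Coordinates, $|\cdot|_\nu$ and $B_\nu$ are defined as
above. Each non-terminal node also carries a symmetric convex set $\Uc_\nu$ of
families in $B_\nu$, indexed by its children, which contains all constant
families in $B_\nu$. A \emph{subtree} may be rooted at any node, and contains
with each of its nodes either all or none of the children.

An \emph{$R$-field} is a family $(P_\nu)$ in $\Pc_L$ with
$(P_\mu-P_\nu)_\mu\in R\,\Uc_\nu$ at all non-terminal nodes. This is the
Lipschitz condition that we need. For $\nu\preceq\mu$ it implies
\[
P_\mu-P_\nu\in R\,\Sigma(\nu,\mu),\qquad\text{where}\quad
\Sigma(\nu,\mu):=\sum_{\nu\preceq\xi\prec\mu}B_\xi .
\]
Note that $\Sigma(\nu,\xi)+\Sigma(\xi,\mu)=\Sigma(\nu,\mu)$.

A \emph{hierarchy of height $h$} consists of convex sets
$\Pc_L\supset\Gamma_0(\nu)\supset\dots\supset\Gamma_h(\nu)$ such that, for
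every $P\in\Gamma_{\ell+1}(\nu)$:
\begin{itemize}
\item[(H1)] for each $\mu\succeq\nu$, the set $P+\Sigma(\nu,\mu)$ meets
$\Gamma_\ell(\mu)$;
\item[(H2)] if $\nu$ is not terminal, there is $(\delta_\mu)\in\Uc_\nu$ with
$P+\delta_\mu\in\Gamma_\ell(\mu)$ for all children $\mu$.
\end{itemize}
A polynomial, or a field, has \emph{level $\ell$} if it lies in $\Gamma_\ell$.
It then has all lower levels too.

\begin{theorem}\label{tree}
There are $h,\eta,R$, depending only on $L,n,D$, such that for every hierarchy
of height $h$ on an $\eta$-tree, each polynomial of level $h$ at the root is
the initial value of an $R$-field of level $0$.
\end{theorem}

Each use of (H2) costs one level, so the task is to regain levels. If the
current polynomial is close to one of high level, we jump to it. If not, the
segment joining them is a direction in which there is room, and we use
induction on the set of such directions.

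In this section the constants $C$ do not depend on $\eta$. We write
$|v|_{\nu,j}$, $|v|_{\nu,\ge j}$ and $|v|_{\nu,>j}$ for the maximum of
$|v_{\nu,\alpha}|$ over the indicated degrees. For $\nu\preceq\mu$ put
\[
\tau_j(\nu,\mu):=\sum_{\nu\preceq\xi\prec\mu}
w_\xi\Big(\frac{r_\nu}{r_\xi}\Big)^j,\qquad
\|v\|^j_{\nu,\mu}:=\max_\alpha|v_{\mu,\alpha}|
\Big(\frac{r_\nu}{r_\mu}\Big)^{\min\{|\alpha|,j\}} .
\]
Both quantities increase with $j$. By Taylor's formula and \eqref{eta}, for
small $\eta$,
\begin{equation}\label{shift}
|r_\nu^{|\alpha|}\partial^\alpha v(x_\mu)-v_{\nu,\alpha}|\le C\eta|v|_\nu,
\qquad |v_{\mu,\alpha}|\le2(r_\mu/r_\nu)^{|\alpha|}|v|_\nu .
\end{equation}
Consequently
\begin{equation}\label{mixed}
\|v\|^j_{\nu,\mu}\le2|v|_\nu\ \text{ for all }v,\qquad
\|v\|^j_{\nu,\mu}\le2\tau_j(\nu,\mu)\ \text{ for }v\in\Sigma(\nu,\mu).
\end{equation}

\begin{definition}
Let $\Ac\subset\Mc$ and let $J$ be the largest degree in $\Ac$. A \emph{frame
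of type $\Ac$} at $\nu$, with constant $K\ge1$ and level $\ell$, consists of a
centre $Z\in\Pc_L$, a linear map $U:\R^\Ac\to\Pc_L$ and a size $\rho>0$ such
that
\[
(Uy)_{\nu,\alpha}=y_\alpha\ \ (\alpha\in\Ac),\qquad |Uy|_\nu\le K|y|,\qquad
Z+Uy\in\Gamma_\ell(\nu)\ \text{ for }|y|\le\rho .
\]
It is \emph{$E$-durable} if $E\tau_J(\nu,\mu)\le\rho$ for all $\mu\succeq\nu$.
A frame of empty type is just a point $Z\in\Gamma_\ell(\nu)$; in that case we
put $J=0$ and $\rho=\infty$.
\end{definition}

Theorem~\ref{tree} is the case $\Ac=\emptyset$ of the next statement.

\begin{proposition}\label{ind}
For every $\Ac\subset\Mc$ there is an integer $h(\Ac)$, and for every $K$ there
are constants $R,E,\eta$, with the following property. If the root of an
$\eta$-tree with a hierarchy carries an $E$-durable frame of type $\Ac$, with
constant $K$ and level $\ell\ge h(\Ac)$, then its centre is the initial value
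of an $R$-field of level $\ell-h(\Ac)$.
\end{proposition}

We need four lemmas. In all of them the given frame is $E$-durable. \emph{The
constants $E$ and $\eta$ are chosen last}: $E$ is as large, and $\eta$ as
small, as the other constants require. None of the others depends on $E$ or
$\eta$. Constants of fields are always at least $1$.

We first explain how to move a frame $(Z,U,\rho)$ of type $\Ac$ from $\nu$ to a
node $\xi\succeq\nu$. Let $p=\#\Ac$ and suppose that
$P^\pm_\alpha\in Z\pm\rho Ue_\alpha+R\Sigma(\nu,\xi)$ for $\alpha\in\Ac$. Put
\begin{equation}\label{Phi}
\Phi(y):=\frac1{2p}\sum_{\alpha,\pm}
\Big(1\pm\frac{py_\alpha}\rho\Big)P^\pm_\alpha .
\end{equation}
For $|y|\le\rho/d$ this is a convex combination, and it lies in
$Z+Uy+R\Sigma(\nu,\xi)$. So the linear part $\Phi'$ of $\Phi$ satisfies
$\|\Phi'y-Uy\|^J_{\nu,\xi}\le4Rd|y|/E$. Let
\[
g(v):=\big(r_\nu^{|\alpha|}\partial^\alpha v(x_\xi)\big)_{\alpha\in\Ac}.
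\]
By \eqref{shift} and \eqref{mixed},
\begin{equation}\label{inv}
|g(Uy)-y|\le\tfrac12|y|,\qquad |g(\Phi'y)-y|\le\tfrac12|y|,\qquad
\|\Phi'y\|^J_{\nu,\xi}\le3K|y| .
\end{equation}
By (H1) we can take $R=1$ and $P^\pm_\alpha$ of level $\ell-1$. We fix such a
choice and call $\Phi$ the \emph{patch} of the frame at $\xi$. For empty type
the patch is one point given by (H1).

We call $X\in\Pc_L$ \emph{admissible} for the frame at $\xi$ if
\[
|g(X-Z)|\le\rho/(20d),\qquad\|X-Z\|^J_{\nu,\xi}\le5K^2\rho .
\]
Then by \eqref{inv} there is a unique $y_X$ with $g(\Phi(y_X))=g(X)$, and
$|y_X|\le\rho/(8d)$. We put
\[
Z_X:=\Phi(y_X)\in\Gamma_{\ell-1}(\xi),\qquad\res X:=X-Z_X .
\]
The residual $\res X$ has zero $\Ac$-coordinates at $\xi$. If $P$ and $X$ are
admissible and $X$ has level $\ell'<\ell$, then
\begin{equation}\label{half}
Z_P+\tfrac12\res X=\tfrac12X+\tfrac12\Phi(2y_P-y_X)\in\Gamma_{\ell'}(\xi).
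\end{equation}

\begin{lemma}\label{res}
Let $X\in Z+v+R\Sigma(\nu,\xi)$, where $|v|_\nu\le K^2\rho$ and
$|v_{\nu,\alpha}|\le\rho/(40d)$ for $\alpha\in\Ac$. Then $X$ is admissible, and
for $j\ge J$
\[
\|\res X-v\|^j_{\nu,\xi}\le CK\big(|g(v)|+R\tau_j(\nu,\xi)\big).
\]
\end{lemma}

\begin{proof}
Admissibility follows from \eqref{shift}, \eqref{mixed} and durability. We have
$\res X=v-Uy_X+\sigma$ with $\sigma\in(R+1)\Sigma(\nu,\xi)$. Since
$g(\res X)=0$, \eqref{inv} gives $|y_X|\le2|g(v)|+4(R+1)\tau_J(\nu,\xi)$. Now
apply \eqref{mixed}.
\end{proof}

For $\Bc\subset\Mc$ we write $\Bc_i=\{\alpha\in\Bc:|\alpha|\le i\}$.

\begin{definition}
A \emph{configuration of degree $j$ and type $\Bc=\Bc_j$} at $\nu$, with
constant $K$, consists of a frame $(Z,U,\rho)$ of type $\Bc$ with constant $K$,
a \emph{width} $\lambda\in(0,K\rho]$, a \emph{current point} $P$ and a
\emph{witness} $W$. We require that $P,W,Z$ have the same $\Bc$-coordinates at
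$\nu$, and that
\[
|P-Z|_\nu\le K\lambda,\qquad|W-Z|_\nu\le K\lambda,\qquad
|W-Z|_{\nu,j}\ge\lambda .
\]
It has \emph{levels $(\ell,\ell')$} if the frame has level $\ell$ and $P,W$
have level $\ell'$.
\end{definition}

\begin{lemma}\label{new}
Consider a frame of type $\Bc$ at $\nu$, with constant $K$ and level $\ell$.
Let $P$ and $X$ be admissible at $\xi$ and have level $\ell'<\ell$, and suppose
that
\[
A:=\max\{|\res P|_\xi,|\res X|_\xi\}>0 .
\]
Then for some $i$ there is a configuration at $\xi$ of degree $i$ and type
$\Bc_i$, with centre $Z_P$, current point $P$, width at least $A/2$, constant
$CK^2$ and levels $(\ell-1,\ell')$. Its frame lies in the patch and is
$E/(4d)$-durable. If $i\ge J$, then $A$ is attained at a coordinate of degree
$i$.
\end{lemma}

\begin{proof}
For $\alpha\in\Bc$ put
\[
u_\alpha=(r_\nu/r_\xi)^{|\alpha|}\Phi'(g\Phi')^{-1}e_\alpha,\qquad
\rho_\alpha=(r_\xi/r_\nu)^{|\alpha|}\rho/(4d).
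\]
The $\Bc$-coordinates of $u_\alpha$ at $\xi$ form the vector $e_\alpha$. If
$|t_\alpha|\le\rho_\alpha$, then $Z_P+\sum t_\alpha u_\alpha=\Phi(y)$ with
$|y|\le\rho/d$. By \eqref{inv}, $|u_\alpha|_{\xi,\ge|\alpha|}\le6K$.

Consider the vectors $\frac12\res P$, $\frac12\res X$, and those
$\rho_\alpha u_\alpha$ for which $|u_\alpha|_\xi>6K$. Each has
$\|\cdot\|^J_{\nu,\xi}$-norm at most $CK^2\rho$. Let $v$ be one of them with
the largest norm $\lambda=|v|_\xi$, and let $i$ be the degree of a coordinate
at which this norm is attained.

If $v=\rho_\alpha u_\alpha$, then $i<|\alpha|\le J$. This proves the last
assertion, and shows that the $\Bc_i$-coordinates of $v$ vanish in all cases.
The point $W=Z_P+v$ has level $\ell'$, either by \eqref{half} or because it
lies in the patch. Also $|P-Z_P|_\xi\le A\le2\lambda$.

For $\alpha\in\Bc_i$ we have
\[
\lambda\le CK^2\rho\,(r_\xi/r_\nu)^{\min\{i,J\}}\le CK^2\rho_\alpha ,
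\qquad |u_\alpha|_\xi\le\max\{6K,\lambda/\rho_\alpha\}\le CK^2 .
\]
So the $u_\alpha$ with $\alpha\in\Bc_i$ give the required frame, of size
$\min_{\alpha\in\Bc_i}\rho_\alpha$. It is $E/(4d)$-durable because
$\tau_{|\alpha|}(\xi,\mu)\le(r_\xi/r_\nu)^{|\alpha|}\tau_J(\nu,\mu)$.
\end{proof}

We now set up the induction. Associate with $\Ac$ the list of the numbers of
its elements of degrees $0,1,\dots,L$, and order these lists lexicographically.
If $\beta\notin\Ac$ and $|\beta|=j$, then $\Ac_j\cup\{\beta\}$ has a larger
list than $\Ac$. So we fix $\Ac$ and \emph{assume Proposition~\ref{ind} for all
such sets} $\Ac_j\cup\{\beta\}$. For $\Ac=\Mc$ this assumes nothing. Let
$h'\ge1$ bound the corresponding integers $h(\Ac_j\cup\{\beta\})$.

The point of the next lemma is that in case (c) the new level does not depend
on the level of $P$.

\begin{lemma}\label{step}
Consider a configuration at $\nu$ of degree $j$ and type $\Ac_j$, with constant
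$K$. Let its frame, $W$ and $P$ have levels $\ell>\ell'\ge\ell''\ge h'$,
respectively. If $\eps>0$ is small in terms of $K$, there is an $R_0$-field of
level $\ell''-h'$ starting at $P$, where $R_0=R_0(K,\eps)$, on a subtree on
which $\tau_j(\nu,\cdot)\le2\eps\lambda$. Each terminal node $\xi$ of this
subtree is terminal in $\Tc$ or satisfies one of the following:
\begin{itemize}
\item[(a)] $P_\xi$ is the current point of a configuration of some degree $i<j$
and type $\Ac_i$, with constant $CK^2$ and levels $(\ell-1,\ell''-h')$;
\item[(b)] $P_\xi\in\Gamma_{\ell-1}(\xi)+R_0B_\xi$;
\item[(c)] $\xi\ne\nu$, $P_\xi$ has level $\ell'-h'$, and
$\|\res P_\xi\|^j_{\nu,\xi}\le\lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\tau_\xi=\tau_j(\nu,\xi)$ and $s_\xi=(r_\xi/r_\nu)^j$. Let $\Tc'$ be the
subtree of the nodes $\xi\succeq\nu$ with $\tau_\xi\le2\eps\lambda$. Choose
$\beta$ of degree $j$ with $|(W-Z)_{\nu,\beta}|\ge\lambda$. Then
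$\beta\notin\Ac$, and we put $\Ac'=\Ac_j\cup\{\beta\}$.

\emph{Step 1: fields starting near $Z$.} Let $t=c_0K^{-2}$ with a small
$c_0=c_0(L,n,D)$. Put $Z^*=Z+t(W-Z)$ and $\lambda'=t\lambda/(2K)$. For
$y'=(y,y_\beta)\in\R^{\Ac'}$ let
\[
U'y'=Uy+a(W-Z),\qquad a=\frac{y_\beta-(Uy)_{\nu,\beta}}{(W-Z)_{\nu,\beta}} .
\]
If $|y'|\le\lambda'$, then $|a|\le t$ and $|y|\le t\rho/2$. By convexity,
$(Z^*,U',\lambda')$ is a frame of type $\Ac'$, with constant $3K^2$ and level
$\ell'$. Its points differ from $Z$ by at most $3tK\lambda$ in norm, and by at
most $\rho/(40d)$ in the $\Ac_j$-coordinates.

Each point $Z^*\pm\frac12\lambda'U'e_\alpha$ is the centre of such a frame of
size $\lambda'/2$. For small $\eps$ these frames are as durable on $\Tc'$ as we
wish. The induction hypothesis gives $R_1$-fields of level $\ell'-h'$ on $\Tc'$
starting at these points, with $R_1=R_1(K)$. Combine them by \eqref{Phi} into
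affine maps $\Phi_\xi$. For each $y$ with $|y|\le\kappa:=\lambda'/(2d)$, the
family $\Phi_\xi(y)$ is an $R_1$-field of level $\ell'-h'$ starting at
$Z^*+U'y$. The first two estimates in \eqref{inv} hold for $U'$, $\Phi'_\xi$
and the map $g'$ associated with $\Ac'$.

\emph{Step 2: a field starting at $P$.} The sets
\[
\widehat\Gamma_i(\xi)=\big(\Gamma_i(\xi)\cap(P+\Sigma(\nu,\xi))\big)
+\{\Phi'_\xi y:|y|\le\kappa\}
\]
form a hierarchy on $\Tc'$ once all $w_\xi$ and $\Uc_\xi$ are multiplied by
$1+2R_1$. Indeed, apply (H1) or (H2) to the first summand and keep $y$ fixed.
For this hierarchy $(P,U',\kappa)$ is a frame of level $\ell''$. For small
$\eps$ the induction hypothesis applies again. In terms of the original weights
it gives an $R_2$-field, $R_2=R_1(1+2R_1)$, of the form
\[
Y_\xi=X_\xi+\Phi'_\xi y_\xi,\qquad Y_\nu=P,\qquad
X_\xi\in\Gamma_{\ell''-h'}(\xi)\cap(P+\Sigma(\nu,\xi)).
\]
Since $\Phi'_\xi y_\xi\in(R_2+1)\Sigma(\nu,\xi)$, we have
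$|y_\xi|\le4(R_2+1)\tau_\xi$.

Define $z_\xi$ by requiring that $g'(\Phi_\xi(z_\xi))$ have the same
$\Ac_j$-entries as $g'(Y_\xi)$ and the same $\beta$-entry as $g'(Z^*)$. As $P$
and $Z^*$ have the same $\Ac_j$-coordinates at $\nu$, we get
$|z_\xi|\le C(\eta K+R_2\eps)\lambda$. Thus, for small $\eps$ and $\eta$,
\begin{equation}\label{yz}
|z_\xi|\le\frac\kappa2,\qquad
|y_\xi|\le\frac\kappa4\cdot\frac{\tau_\xi}{\eps\lambda}\le\frac\kappa2 .
\end{equation}

\emph{Step 3: passing from $Y$ to $\Phi$.} Let
$\theta_\xi=\min\{1,\tau_\xi/(\eps\lambda)\}$. Its increment $\vartheta_\xi$
from $\xi$ to a child does not depend on the child, and
$\vartheta_\xi\le w_\xi/(\eps\lambda s_\xi)$. Put
\[
P_\mu=(1-\theta_\mu)Y_\mu
+\sum_{\nu\preceq\xi\prec\mu}\vartheta_\xi\Phi_\mu(z_\xi).
\]
Then $P_\nu=P$. For $\mu\ne\nu$,
\[
P_\mu=(1-\theta_\mu)X_\mu+\theta_\mu\Phi_\mu(\bar z_\mu),\qquad
\bar z_\mu=\theta_\mu^{-1}\Big((1-\theta_\mu)y_\mu
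+\sum_{\nu\preceq\xi\prec\mu}\vartheta_\xi z_\xi\Big),
\]
and $|\bar z_\mu|\le\kappa$ by \eqref{yz}. So $P_\mu$ has level $\ell''-h'$.

Put $X'_\xi=\Phi_\xi(z_\xi-y_\xi)$. By Lemma~\ref{res}, the points
$X_\xi,X'_\xi,P_\xi$ are admissible for the given frame, and their residuals
have $\|\cdot\|^j_{\nu,\xi}$-norm at most $K'\lambda$, where $K'=CK^2$. The
choice of $z_\xi$ gives
\begin{equation}\label{diff}
\Phi_\xi(z_\xi)-Y_\xi=X'_\xi-X_\xi=\res X'_\xi-\res X_\xi .
\end{equation}
On each branch stop at the first node $\xi$ where one of the following occurs.

\begin{itemize}
\item One of the three residuals has $|\cdot|_\xi$-norm greater than
$K'\lambda s_\xi$. Apply Lemma~\ref{new} to $P_\xi$ and the corresponding
point. The coordinates of degree at least $j$ of their residuals are at most
$K'\lambda s_\xi$. So $i<j$, and (a) holds.
\item The first event does not occur, and $w_\xi>\eps\lambda s_\xi$. Then
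$|\res P_\xi|_\xi\le K'w_\xi/\eps$, and (b) holds.
\item $\theta_\xi=1$. Then $P_\xi=\Phi_\xi(\bar z_\xi)$ has level $\ell'-h'$.
By Lemma~\ref{res},
$\|\res P_\xi\|^j_{\nu,\xi}\le CK(tK+R_1\eps)\lambda\le\lambda$, and (c) holds.
\end{itemize}

If none of these occurs at $\xi$, its children belong to $\Tc'$. The family
$(P_\mu-P_\xi)_\mu$ is then a convex combination of increments of $R_2$-fields,
plus the constant family $\vartheta_\xi(\Phi_\xi(z_\xi)-Y_\xi)$. By
\eqref{diff} the latter lies in $(2K'/\eps)B_\xi$. So we may take
$R_0=R_2+2K'/\eps$.
\end{proof}

We now eliminate case (c) by iteration. Neither the constants nor the levels
may deteriorate with the number of iterations.

\begin{lemma}\label{iter}
Consider a configuration at $\nu$ of degree $j$ and type $\Ac_j$, with constant
$K$ and levels $(\ell,\ell')$, where $2h'+1\le\ell'\le\ell-2$. There is an
$R_3$-field of level $\ell'-2h'-1$ starting at its current point, where
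$R_3=R_3(K)$, on a subtree each of whose terminal nodes $\xi$ is terminal in
$\Tc$ or satisfies one of the following:
\begin{itemize}
\item[(a)] $P_\xi$ is the current point of a configuration of some degree $i<j$
and type $\Ac_i$, with constant $CK^4$ and levels $(\ell-2,\ell'-2h'-1)$;
\item[(b)] $P_\xi\in\Gamma_{\ell-2}(\xi)+R_3B_\xi$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $(Z,U,\rho)$ be the given frame, and let $\Cc$ be the convex hull of its
points and the given witness. Put $s_\xi=(r_\xi/r_\nu)^j$. Along each branch we
construct configurations of degree $j$ and type $\Ac_j$ at nodes
$\nu=\nu_0\prec\nu_1\prec\cdots$, starting with the given one. Some indices,
including $0$, will be called \emph{fresh}. The $a$-th configuration has these
properties:
\begin{itemize}
\item its constant is a fixed $K_1=CK^2$, and its width is
$\lambda_as_{\nu_a}$;
\item its frame, witness and current point have levels $\ell-1$, $\ell'-1$ and
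$\ell'-1-h'$, and the witness has level $\ell'$ if $a$ is fresh;
\item its frame and witness lie in $\Cc+\Sigma(\nu,\nu_a)$.
\end{itemize}

Apply Lemma~\ref{step} to the $a$-th configuration, with a fixed small
$\eps=\eps(K_1)$, and put $R_3=R_0(K_1,\eps)$. Its cases (a) and (b) give those
of the present lemma. Let $\mu$ be a node where (c) holds, and put $P=P_\mu$.

By Lemma~\ref{res}, $P$ is admissible for the $b$-th frame for every $b\le a$.
Let $Z^b$ be the corresponding point $Z_P$. For fresh $b$, move the $b$-th
witness to $\mu$ by (H1), and let $W^b$ be the point obtained from it by
\eqref{half} for the $b$-th frame. All these points lie in
$\Cc+\Sigma(\nu,\mu)$ and have the same $\Ac_j$-coordinates at $\mu$ as $P$.
The points $Z^b$ have level $\ell-2\ge\ell'$, and the $W^b$ have level
$\ell'-1$. Put
\[
\lambda_{a+1}=\max\big\{\lambda_a/8,\ |Z^a-Z^0|_{\mu,j}/s_\mu\big\},
\]
and call $a+1$ fresh if the second entry attains the maximum.

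\emph{The new witness.} If $a+1$ is fresh, put $X=Z^a$. Otherwise let $b$ be
the last fresh index. Then $\lambda_i=8^{b-i}\lambda_b$ for $b\le i\le a+1$, so
$\tau_j(\nu_b,\mu)\le3\eps\lambda_bs_{\nu_b}$. Apply Lemma~\ref{res} with $v$
equal to the $b$-th witness minus the $b$-th centre. Together with
\eqref{shift}, it gives
\[
|W^b-Z^b|_{\mu,j}\ge\tfrac12\big(1-CK_1^2\eta-CK_1\eps\big)\lambda_bs_\mu
\ge\tfrac14\lambda_bs_\mu\ge2\lambda_{a+1}s_\mu .
\]
Let $X$ be whichever of $W^b,Z^b$ is farther from $Z^0$ in $|\cdot|_{\mu,j}$.
In both cases the segment $[Z^0,X]$ contains a point $W$ with
$|W-Z^0|_{\mu,j}=\lambda_{a+1}s_\mu$. This point has the level required of the
new witness.

\emph{Higher degrees.} Let $u$ be the difference of two points of
$\Cc+\Sigma(\nu,\mu)$ with the same $\Ac_j$-coordinates at $\mu$. Then
$u\in Uy+v+2\Sigma(\nu,\mu)$ with $|v|_\nu\le K\lambda_0$, and \eqref{inv}
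gives $|y|\le C(K\lambda_0+\tau_j(\nu,\mu))$. By \eqref{shift},
\[
\frac{|u|_{\mu,>j}}{s_\mu}
\le CK^2\Big(\lambda_0\frac{r_\mu}{r_\nu}
+\sum_{\nu\preceq\xi\prec\mu}\frac{w_\xi}{s_\xi}\,\frac{r_\mu}{r_\xi}\Big)
\le CK^2\sum_{b\le a}\eta^{a+1-b}\lambda_b\le\lambda_{a+1}.
\]
Here we used that the terms $w_\xi/s_\xi$ from the $b$-th application of
Lemma~\ref{step} sum to at most $2\eps\lambda_b$, that each application
descends at least one generation, and that
$\lambda_b\le8^{a+1-b}\lambda_{a+1}$. By (c),
$|P-Z^a|_{\mu,\ge j}\le\lambda_as_\mu$. Hence
\begin{equation}\label{high}
|W-Z^0|_{\mu,\ge j}=\lambda_{a+1}s_\mu,\qquad
|P-Z^0|_{\mu,\ge j}\le9\lambda_{a+1}s_\mu .
\end{equation}

\emph{The new frame.} Both $P$ and $W$ are admissible for the \emph{original}
frame, whose constant is $K$. For $W$ this holds because $g(W)=g(P)$ and
$W\in\Cc+\Sigma(\nu,\mu)$. Their residuals are $P-Z^0$ and $W-Z^0$. Apply
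Lemma~\ref{new}. If $i<j$, we stop at $\mu$ with (a).

If $i\ge j$, we get a frame of type $\Ac_j$ in $\Cc+\Sigma(\nu,\mu)$, with
centre $Z^0$, constant $CK^2$ and level $\ell-1$. Its size $\rho'$ satisfies
$\lambda_{a+1}s_\mu\le A\le CK^2\rho'$. By the last assertion of
Lemma~\ref{new} and \eqref{high}, $A\le9\lambda_{a+1}s_\mu$. So this frame, $P$
and $W$ form the next configuration, at $\nu_{a+1}=\mu$.

Since $\Tc$ is finite, the construction ends.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{ind}]
Put $h(\Ac)=2L+4+(L+1)(2h'+1)$ and $\ell'=\ell-2L-4$. We construct the field
from the root downwards, starting with the centre $Z$.

Suppose that it has reached a non-terminal node with a value $P$ of level
$\ell'$. By Lemma~\ref{res}, $P$ is admissible for the frame at the root. If
$\res P=0$, then $P$ has level $\ell-1$. Otherwise Lemma~\ref{new}, with $X=P$,
gives a configuration with levels $(\ell-1,\ell')$. Apply Lemma~\ref{iter}, and
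apply it again whenever case (a) occurs. The degree drops each time, so there
are at most $L+1$ applications along a branch. All values obtained have level
$\ell-h(\Ac)$.

In either case each branch ends, or reaches a node $\xi$ with
\[
P_\xi\in\Gamma_{\ell'+1}(\xi)+R_4B_\xi .
\]
Here $R_4$ is the largest of the constants $R_3$ for $L+1$ successive
applications, so it depends only on $K$. By (H2), an increment in
$(R_4+1)\Uc_\xi$ gives values of level $\ell'$ at all children of $\xi$. From
each child we repeat the procedure, again using the frame at the root.

The result is an $R$-field on $\Tc$ with $R=R_4+1$. The frame of every
configuration used comes from the frame at the root by at most $2L+3$
applications of Lemma~\ref{new}. So it is $E(4d)^{-2L-3}$-durable, and its
constant is bounded in terms of $K$. Hence $E$ and $\eta$ can be chosen in
terms of $K$ to meet all the requirements above.
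\end{proof}

\section{Selections of polynomial-set valued mappings}

We quote the finiteness principle for shape fields. It is due to Fefferman,
Israel and Luli \cite{FIL} for $D=1$, and to Jiang, Luli and O'Neill
\cite[Theorem 2.4]{JLO} in general. We state only the consequence for Whitney
fields.

\begin{theorem}\label{shape}
For every $q\ge1$ there is $k^\#=k^\#(q,n,D)$ with the following property. Let
$\mathcal E$ be a finite subset of a cube of side $1$. Let
$\mathcal H(x,M)\subset\Pc_{q-1}$, for $x\in\mathcal E$ and $M>0$, be convex
and increase with $M$. Assume that
\[
T^{q-1}_x(\varphi_1^2H_1+\varphi_2^2H_2)\in\mathcal H(x,C_wM)
\]
whenever $H_1,H_2\in\mathcal H(x,M)$, $0<\delta\le1$, and
$\varphi_1,\varphi_2$ are scalar polynomials of degree less than $q$ with
$T^{q-1}_x(\varphi_1^2+\varphi_2^2)=1$ and
\[
|\partial^\alpha(H_1-H_2)(x)|\le M\delta^{q-|\alpha|},\qquad
|\partial^\alpha\varphi_i(x)|\le\delta^{-|\alpha|}\qquad(|\alpha|<q).
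\]
Suppose that, for some $M$, every subset of $\mathcal E$ with at most $k^\#$
points carries polynomials $H_x\in\mathcal H(x,M)$ with
\begin{equation}\label{wh}
|\partial^\alpha(H_x-H_y)(x)|\le M\|x-y\|^{q-|\alpha|}\qquad(|\alpha|<q).
\end{equation}
Then $\mathcal E$ carries such polynomials with $M$ replaced by $C'M$, where
$C'=C'(C_w,q,n,D)$.
\end{theorem}

We return to the setting of Section 3, with $S$ finite, stable sets $G(x)$, and
$h,\eta$ from Theorem~\ref{tree}. Let $k^\#$ serve for all $q\le L+1$. For
$\nu$ of generation $i$ and $S'\subset S\cap Q_\nu$, let $\Gamma(\nu,S',M)$ be
the set of $P\in\Pc_L$ for which there are $a$-blocks $u_a$ of size $M$,
$i\le a\le I$, with
\begin{equation}\label{Gam}
T^k_x\Big(P+\sum_{a=i}^Iu_a\Big)\in G(x),\qquad x\in S' .
\end{equation}
This set is convex. For a large constant $A_0$ put $M_\ell=A_0^{h+1-\ell}$ and
$N_\ell=(k^\#d+1)^\ell$, and define
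\[
\Gamma_\ell(\nu)=\bigcap\big\{\Gamma(\nu,S',M_\ell):
S'\subset S\cap Q_\nu,\ \#S'\le N_\ell\big\},\qquad0\le\ell\le h .
\]

\begin{lemma}\label{hier}
If $A_0=A_0(k,m,n,D)$ is large enough, these sets form a hierarchy once all
$w_\nu$ and $\Uc_\nu$ are multiplied by $M_0$.
\end{lemma}

\begin{proof}
We keep the original meaning of $w_\nu$, $\Uc_\nu$ and $\Sigma$. Call a mapping
$u$ \emph{$M$-small at $\mu$} if $|\nabla^ju|\le CMw_\mu r_\mu^{-j}$ on
$2Q_\mu$ for $j\le L+1$. After multiplication by a cutoff equal to $1$ near
$Q_\mu$, it becomes a block of size $CM$ of the generation of $\mu$.

\emph{Proof of (H1).} Suppose that \eqref{Gam} holds, and let $\mu\succ\nu$
have generation $i'$. Put $q=q_{i'-1}$ and
\[
H=\sum_{i\le a<i'-1}T^L_{x_\mu}u_a+T^{q-1}_{x_\mu}u_{i'-1},
\]
where $T^{-1}=0$. By the definition of $b_{a,j}$, each monomial of
$T^L_{x_\mu}u_a$ lies in $CMB_\xi$, where $\xi$ is the ancestor of $\mu$ of
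generation $a$ or $a+1$. By \eqref{b1}, the last term lies in $CMB_\xi$ for the
parent $\xi$ of $\mu$. Thus $H\in CM\Sigma(\nu,\mu)$. By Taylor's theorem,
\eqref{b1} and \eqref{b2}, the mapping $\sum_{i\le a<i'}u_a-H$ is $M$-small at
$\mu$. Hence
\begin{equation}\label{move}
P+H\in\Gamma(\mu,S'\cap Q_\mu,CM).
\end{equation}
Now let $P\in\Gamma_{\ell+1}(\nu)$ and consider the convex sets
\[
\Gamma(\mu,S',M_\ell)\cap\big(P+M_0\Sigma(\nu,\mu)\big),\qquad
S'\subset S\cap Q_\mu,\quad\#S'\le N_\ell .
\]
Any $d+1$ of them meet, by \eqref{move} applied to the union of the sets $S'$.
By Helly's theorem all of them meet.

\emph{Proof of (H2).} Let $P\in\Gamma_{\ell+1}(\nu)$ and $q=q_i$. If $q=0$,
then \eqref{move} holds for every child with $H=0$, and we take
$\delta_\mu=0$. Let $q\ge1$ and choose units in which $r_\nu=w_\nu=1$. Then
$w_\mu\approx r_\mu^q$ for the children $\mu$. Let $\mathcal H(x_\mu,M)$
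consist of the $H\in\Pc_{q-1}$ such that $|H|_\nu\le M$ and
$P+H\in\Gamma(\mu,S',M)$ for all $S'\subset S\cap Q_\mu$ with $\#S'\le N_\ell$.

We check the first assumption of Theorem~\ref{shape}, with $C_w=C$. In its
notation, the polynomial in question is
\[
H=H_2+T^{q-1}_{x_\mu}\big(\varphi_1^2(H_1-H_2)\big).
\]
We have $|\partial^\alpha(H-H_2)(x_\mu)|\le CM\delta^{q-|\alpha|}$, so
$|H|_\nu\le CM$. Let $C_0$ be a large constant. If $\delta\le C_0r_\mu$, then
$H-H_2$ is $M$-small at $\mu$, and so $H\in\mathcal H(x_\mu,CM)$.

If $\delta>C_0r_\mu$, then $\varphi_1^2+\varphi_2^2\ge1/2$ on $2Q_\mu$. There
the function $\theta=\varphi_1^2/(\varphi_1^2+\varphi_2^2)$ takes values in
$[0,1]$ and satisfies $|\nabla^j\theta|\le C\delta^{-j}$. It has the same
$(q-1)$-jet at $x_\mu$ as $\varphi_1^2$. Given $S'$, let
$F_t=P+H_t+\sum_au_a^t$, $t=1,2$, be as in \eqref{Gam} for the node $\mu$. By
\eqref{stable}, $F=\theta F_1+(1-\theta)F_2$ satisfies the constraints on $S'$.
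With $f=\theta(H_1-H_2)$ we have
\[
F=P+H+\big(f-T^{q-1}_{x_\mu}f\big)
+\sum_a\big(\theta u_a^1+(1-\theta)u_a^2\big).
\]
Since $|\nabla^jf|\le CM\delta^{q-j}$ on $2Q_\mu$, the first bracket is
$M$-small at $\mu$. After the same cutoff, the terms of the sum are blocks of
size $CM$. So again $H\in\mathcal H(x_\mu,CM)$.

Next fix at most $k^\#$ children. Consider the families $(H_\mu)$ on them that
satisfy \eqref{wh} and $|H_\mu|_\nu\le M$, with $M=CM_{\ell+1}$. They form a
convex set of dimension at most $k^\#d$. Any $k^\#d+1$ of the conditions
$P+H_\mu\in\Gamma(\mu,S',M)$, $\#S'\le N_\ell$, can be met in this set. Indeed,
take blocks as in \eqref{Gam} for the union of the sets $S'$, put
$H_\mu=T^{q-1}_{x_\mu}u_i$, and use \eqref{b1} and \eqref{move}. By Helly's
theorem all these conditions can be met at once.

Theorem~\ref{shape} now gives $H_\mu\in\mathcal H(x_\mu,CM_{\ell+1})$ for all
children, satisfying \eqref{wh} with $M=CM_{\ell+1}$. Since
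$w_\mu\approx r_\mu^q$, we have $(H_\mu)\in CM_{\ell+1}\Uc_\nu$. For large
$A_0$ this is (H2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $N=N_h$ and first let $S$ be finite. By the hypothesis and
Lemma~\ref{blocks}(b), $0\in\Gamma_h(\nu)$ for every $\nu$ of generation $0$.
By Lemma~\ref{hier} and Theorem~\ref{tree}, each tree carries an $RM_0$-field
of level $0$ starting at $0$. A cube of generation $I$ contains at most one
point of $S$, and $N_0=1$. So Lemma~\ref{glue} applies and gives a selection of
norm at most $\gamma=CRM_0$.

By \eqref{approx} and the Arzel\`a--Ascoli theorem, closed balls of $\X$ are
compact for locally uniform convergence of the derivatives of order at most
$k$. Each condition $T^k_xF\in G(x)$ is closed in this topology. The case of
arbitrary $S$ follows by the finite intersection property.
\end{proof}

Our last argument removes points from the support of a separating functional,
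an idea used for $m=1$ in \cite{BM,JLO}.

\begin{proof}[Proof of Theorem~\ref{number}]
Hyperplanes are convex, so only one inequality needs proof. Let $N'$ be a
finiteness number for hyperplanes, with norm bound $\gamma'$. We prove the
following claim. \emph{If $N'<\#S<\infty$ and $\Kc$ has selections of norm at
most $1$ on all proper subsets of $S$, then it has a selection on $S$ of norm
at most $2\gamma'+2$.} By induction, the claim leads from sets of $N'$ points
to sets of $N$ points, and Theorem~\ref{main} then finishes the proof.

Suppose that the claim fails. The restriction of the unit ball of $\X$ to $S$
is a compact convex neighbourhood of $0$. By separation there are vectors
$a_x\in\R^D$ such that, with
\[
p(t)=\sup_{\|F\|_\X\le1}\sum_{x\in S}t_x\langle a_x,F(x)\rangle
\quad(t\in\R^S),\qquad
c_x=\inf_{y\in\Kc(x)}\langle a_x,y\rangle ,
\]
we have $p(\mathbf 1)=1$ and $\sum c_x>2\gamma'+2$. The hypothesis gives
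\begin{equation}\label{dual}
\sum t_xc_x\le p(t)\qquad\text{if $t\ge0$ and $t$ vanishes somewhere.}
\end{equation}
In particular no $a_x$ is zero, since otherwise $\sum c_x\le1$. So $p$ is a
norm.

Let $\kappa$ be the maximum of $\max_x|t_x|$ over all $t$ with $p(t)\le1$ and
at most $N'$ non-zero entries. Fix $x_0\in S$, and prescribe
$\langle a_x,F(x)\rangle$ to be $1/\kappa$ at $x_0$ and $0$ at the other points
of $S$. By separation and the definition of $\kappa$, these hyperplane
constraints have selections of norm at most $1$ on all subsets of at most $N'$
points. So they have a selection on $S$ of norm at most $\gamma'$, whence
$1/\kappa\le\gamma'p(\mathbf 1)=\gamma'$.

Thus there is a $t$ that vanishes somewhere and satisfies $\max|t_x|=1$ and
$p(t)\le\gamma'$. The functions
\[
\frac{t-\min t}{\max t-\min t}\qquad\text{and}\qquad
\frac{\max t-t}{\max t-\min t}
\]
are non-negative and sum to $\mathbf 1$. Each vanishes somewhere and has
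$p$-norm at most $\gamma'+1$. By \eqref{dual}, $\sum c_x\le2\gamma'+2$, a
contradiction.
\end{proof}

\end{document}
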